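\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{say}[thm]{}
\newtheorem{ques}[thm]{Question}

\newcommand{\p}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Fano}{\mathbf{Fano}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Tr}{Tr}

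\begin{document}

\title{Universality of moduli spaces of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every quotient of a quasi-projective scheme by a proper, linearized action of a
linear algebraic group is a closed subspace of a separated moduli space of Fano
manifolds. It is enough to use divisors of bidegree $(2,1)$ in a product of two
projective spaces. Thus Koll\'ar's theorem on smooth toric varieties holds for
every smooth variety, with Fano manifolds of Picard number $2$, and his
universality conjecture holds within this class.
\end{abstract}

\maketitle

Moduli spaces of smooth polarized varieties arise as quotients $U/\Aut(\p)$,
where $U$ is open in the Hilbert scheme of a projective space $\p$. For a proper
action the quotient is a separated algebraic space \cite{Kol97}, \cite{KM}. It
is quasi-projective if the canonical class is semiample \cite{Vie}, but not in
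general. Koll\'ar proved that every smooth toric variety parametrizes the
isomorphism classes in some family of smooth polarized varieties
\cite[Cor.~9]{Kol06}. The same follows for smooth proper varieties in which any
two points have a common affine neighborhood. For a class of toric varieties he
also found closed embeddings into separated quotients $U/\Aut(\p)$
\cite[Prop.~29]{Kol06}, and he conjectured that every quotient of a
quasi-projective scheme by a proper action has such an embedding
\cite[Conj.~42]{Kol06}.

Koll\'ar's varieties are repeated blow ups, with a polarization chosen to
remember the exceptional divisors. One could hope that Fano manifolds behave
better. Their polarization is canonical, their deformations are unobstructed,
and the K\"ahler--Einstein ones have a quasi-projective moduli space \cite{LWX}.

We show that the separated moduli spaces of Fano manifolds of Picard number $2$
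are already universal (\ref{main}), and that the conjecture holds for them
(\ref{conj}). They contain every separated algebraic space with the resolution
property, and for fine moduli spaces this condition is also necessary
(\ref{res}). Without separatedness, we obtain every linear algebraic group as
the automorphism group of a Fano manifold (\ref{aut}), and every algebraic space
as a moduli space in a weak sense (\ref{weak}). The case of Picard number $1$
remains open.

Universality theorems of a local nature were proved by Vakil \cite{Vak} for
singularities of moduli spaces and by Bragg and Lieblich \cite{BL} for residual
gerbes. Florence \cite{Flo} realized every linear algebraic group as the
automorphism group of a blow up of a projective space, without the Fano
condition.

The stack of Fano manifolds is smooth, so a singular quotient cannot be open in
it. The main difficulty is therefore to keep the action proper on a whole
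neighborhood of the family we construct. In the toric setting the analogous step
is W{\l}odarczyk's embedding theorem \cite{Wlo}, which needs the above condition
on pairs of points. We avoid that condition by using Grassmannians, together
with a consequence (\ref{subquot}) of Beilinson's method of resolving the
diagonal \cite{Bei}.

The ground field $k$ is algebraically closed of characteristic $0$. The schemes
and algebraic spaces to be embedded are quasi-separated and of finite type over
$k$; they may be nonreduced. An \emph{embedding} is a locally closed immersion,
and $\p(V)$ is the space of lines in $V$. An action is \emph{linearized} if there
is an ample equivariant line bundle. For a connected linear group acting on a
normal quasi-projective variety this is automatic \cite{Sum}. Quotient stacks
are written in square brackets, and $\Fano$ is the stack of smooth projective
varieties with ample anticanonical class.

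\section{The examples}

\begin{say}[Divisors of bidegree $(2,1)$]\label{divisors}
Let $B$ be a vector space of dimension $b\geq 3$ and $\Lambda\subset\Sym^2B$ a
subspace of dimension $c$. Its annihilator $L\subset\Sym^2B^*$ is a linear
system of quadrics on $\p(B)$. We always assume that $m:=\dim L>b$. The system
$L$ is base point free if and only if $\Lambda$ contains no nonzero square. Let
$\Gr^\circ\subset\Gr(c,\Sym^2B)$ be the open set where this holds. For
$\Lambda\in\Gr^\circ$ set
\[
X_\Lambda:=\{(y,f)\in\p(B)\times\p(L): f(y)=0\}.
\]
This is a $\p^{m-2}$-bundle over $\p(B)$. So it is smooth and rational, and its
Picard group has basis $\cO(1,0),\cO(0,1)$. Its anticanonical bundle
$\cO(b-2,m-1)$ is very ample.
\end{say}

\begin{lem}\label{open}
The family $X_\Lambda$ defines an open embedding
$[\Gr^\circ/\PGL(B)]\to\Fano$.
\end{lem}

\begin{proof}
Set $X=X_\Lambda$. The bundles $\cO(-2,-1)$, $\cO(-1,-1)$ and $\cO(-2,0)$ on
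$\p(B)\times\p(L)$ have no cohomology. Hence $\cO_X$, $\cO_X(1,0)$ and
$\cO_X(0,1)$ have no higher cohomology, and their spaces of sections are $k$,
$B^*$ and $L^*$.

Both projections of $X$ have positive dimensional fibers, so $\cO_X(1,0)$ and
$\cO_X(0,1)$ span the nef cone. Since $m\neq b$, an isomorphism
$X_\Lambda\to X_{\Lambda'}$ preserves each of them. It thus extends uniquely to
\[
g\times h:\p(B)\times\p(L)\to\p(B)\times\p(L').
\]
The equation of $X_\Lambda$, viewed in $\Hom(L,\Sym^2B^*)$, is the inclusion of
$L$. Therefore $gL=L'$ and $h$ is induced by $g$. This shows that our morphism
is fully faithful on $k$-points.

Take a deformation of $X$ over a local Artin algebra. By the vanishing above,
the two line bundles extend uniquely and their sections extend. They embed the
deformation into $\p^{b-1}\times\p^{m-1}$ as a divisor of bidegree $(2,1)$,
uniquely up to automorphisms of the two factors. Its equation is a deformation
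of $L$, and isomorphisms are described as before. So our morphism is an
equivalence on deformation groupoids, hence \'etale. Its diagonal is \'etale and
bijective on $k$-points. Thus it is an \'etale monomorphism, that is, an open
embedding.
\end{proof}

\begin{say}[A separated open set]\label{omega}
Fix an integer $s\geq0$ and set $\varphi(j)=\min\{j^2/4,\,s\}$. Let
$\Omega_s\subset\Gr(c,\Sym^2B)$ consist of those $\Lambda$ that satisfy the
following for every $1\leq j\leq b/2$.

\smallskip
(\ref{omega}.1) For every subspace $B'\subset B$ of dimension $j$, the space
$\Lambda\cap\Sym^2B'$ has dimension $\leq\varphi(j)$.

\smallskip
(\ref{omega}.2) For every quotient $B\to B''$ of dimension $j$, the image of
$\Lambda$ in $\Sym^2B''$ has dimension $>\varphi(j)$.

\smallskip
Since Grassmannians are proper, $\Omega_s$ is open. It is $\PGL(B)$-invariant,
and the case $j=1$ of (\ref{omega}.1) shows that $\Omega_s\subset\Gr^\circ$.
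\end{say}

\begin{lem}\label{proper}
The action of $\PGL(B)$ on $\Omega_s$ is proper.
\end{lem}

\begin{proof}
Let $\Lambda,\Lambda'$ be $k[[t]]$-points of $\Omega_s$, and let $g$ be a
$k((t))$-point of $\PGL(B)$ that carries the generic fiber of $\Lambda$ to that
of $\Lambda'$. We have to show that $g$ is defined over $k[[t]]$. After changing
bases over $k[[t]]$ in the source and the target, $g$ is diagonal with entries
$t^{w_1},\dots,t^{w_b}$.

Suppose that the $w_i$ are not all equal. Then the smallest or the largest of
them occurs $j\leq b/2$ times. Exchanging $\Lambda$ and $\Lambda'$ if needed, we
may assume that it is the smallest, and by scaling that it is $0$. Now $g$
reduces modulo $t$ to a linear map $\bar g$ of rank $j$. As $\Lambda'$ is
saturated, $g\Lambda\subset\Lambda'$. On the special fibers this gives
\[
\bar g(\bar\Lambda)\subset\bar\Lambda'\cap\Sym^2(\bar gB).
\]
The left side has dimension $>\varphi(j)$ and the right side has dimension
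$\leq\varphi(j)$, a contradiction.
\end{proof}

So each $[\Omega_s/\PGL(B)]$ is a smooth, separated, open Deligne--Mumford
substack of $\Fano$. Using the anticanonical embeddings, it can also be written
as $[U/\Aut(\p)]$ with $U\subset\Hilb(\p)$ open. In particular it is a locally
versal moduli problem as in \cite[(1.3)]{Kol06}. Our main result says that these
stacks contain all proper linearized quotients.

\begin{thm}\label{main}
Let $G$ be a linear algebraic group with a linearized action on a
quasi-projective scheme $W$.
\begin{enumerate}
\item For suitable $B$ and $c$ there are an inclusion $G\subset\PGL(B)$ and a
$G$-equivariant morphism $W\to\Gr^\circ$ which induce an embedding
\[
[W/G]\longrightarrow[\Gr^\circ/\PGL(B)]\subset\Fano.
\]
\item If the action on $W$ is proper, these can be chosen so that $W$ maps into
some $\Omega_s$. Thus $[W/G]$ is a closed substack of a smooth, separated, open
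substack of $\Fano$, and $W/G$ is a closed subspace of its coarse moduli space.
\end{enumerate}
\end{thm}

The proof takes up Sections 2--4. We first list some consequences. Recall that
an algebraic space has the \emph{resolution property} if every coherent sheaf on
it is a quotient of a vector bundle.

\begin{cor}\label{res}
For a separated algebraic space $S$ the following are equivalent.
\begin{enumerate}
\item $S$ has the resolution property.
\item $S$ is a closed subspace of a smooth, separated algebraic space which is
open in $\Fano$ and parametrizes manifolds of Picard number $2$.
\item $S$ embeds into $[\Hilb(\p)/\Aut(\p)]$ for some projective space $\p$.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite[Thm.~1.1]{Tot} and \cite[Thm.~1.1]{Gro17}, (1) implies that
$S=[W/\GL_r]$ with $W$ quasi-affine. The action is linearized by $\cO_W$, and it
is proper since $S$ is separated. In a separated Deligne--Mumford stack the
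points with trivial stabilizer form an open algebraic space. So (\ref{main})
gives (2). The anticanonical embedding shows that (2) implies (3). Finally, (3)
presents $S$ as the quotient stack of a linearized action. Such stacks have the
resolution property by a theorem of Thomason; see \cite[Thm.~2.1]{Tot}.
\end{proof}

All smooth varieties have the resolution property \cite[\S2]{Tot}, and so do all
separated schemes of dimension $2$ \cite{Gro12}. Each of them is therefore the
base of a family of pairwise nonisomorphic Fano manifolds without automorphisms.
This includes Hironaka's threefold, which does not embed into any toric variety.
We also see that a separated algebraic space with the resolution property always
embeds into a smooth, separated one.

Taking $W$ to be a point in (\ref{main}.1) gives the following.

\begin{cor}\label{aut}
Every linear algebraic group is the automorphism group of a Fano manifold of
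Picard number $2$.\qed
\end{cor}

Koll\'ar's conjecture asks in addition for an equivariant map from $W$ itself to
the Hilbert scheme. Such a map can be an embedding only if the action is
linearized, because the action on the Hilbert scheme is. Under this necessary
assumption we prove the conjecture in Section 5, again with Fano manifolds.

\begin{thm}\label{conj}
Let $G$ be a linear algebraic group with a proper, linearized action on a
quasi-projective scheme $W$. Then there are a projective space $\p$, an
inclusion $G\subset\Aut(\p)$, an invariant open set $U\subset\Hilb(\p)$ and a
$G$-equivariant closed embedding $W\to U$ such that
\begin{enumerate}
\item $U$ is smooth and parametrizes Fano manifolds of Picard number $2$,
\item the action of $\Aut(\p)$ on $U$ is proper, and
\item $W/G\to U/\Aut(\p)$ is a closed embedding.
\end{enumerate}
\end{thm}

The toric theorem \cite[Cor.~9]{Kol06} is stated for the weak notion of moduli
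space given in \cite[(1.2)]{Kol06}. For that notion we need no hypothesis on the
space. The proof is in Section 6.

\begin{cor}\label{weak}
For every algebraic space $S$ there are an \'etale surjection $h:T\to S$ and a
family of Fano manifolds $X_t$ of Picard number $2$ over $T$ such that, for
$t,t'\in T(k)$, we have $X_t\cong X_{t'}$ exactly when $h(t)=h(t')$.
\end{cor}

\section{Subquotients of a fixed bundle}

Properness of the action on $W$ enters the proof of (\ref{main}) only through
the next result. The point is that $A_0$ does not depend on $F$. Representations
are finite dimensional, and a subbundle has locally free quotient.

\begin{prop}\label{subquot}
Let $Q$ be a quasi-projective scheme with a proper, linearized action of
$\Gamma=\GL_r$. There is a representation $A_0$ of $\Gamma$ with the following
property. For every representation $F$ there are an integer $n$, an equivariant
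subbundle $\cK\subset A_0^{\oplus n}\otimes\cO_Q$ of constant rank and an
equivariant surjection $\cK\to F\otimes\cO_Q$.
\end{prop}

Set $\cS=[Q/\Gamma]$. We need finite dimensional cohomology groups, so we start
with a compactification.

\begin{lem}\label{compactify}
There is a separated algebraic space $\bar Q$ of finite type with a
$\Gamma$-action, containing $Q$ as an invariant open set, such that
$\bar\cS=[\bar Q/\Gamma]$ satisfies the following.
\begin{enumerate}
\item The graph $\delta:\cS\to\cS\times\bar\cS$ of the inclusion is finite.
\item Coherent sheaves on $\bar\cS$ have finite dimensional cohomology.
\item There is a $d$ such that, for every affine scheme $T$, quasi-coherent
sheaves on $T\times\bar\cS$ have no cohomology in degrees $>d$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite{Kol97}, \cite{KM}, the stack $\cS$ has a separated coarse space $S$.
\'Etale locally on $S$, it is the quotient of an affine scheme by a finite
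group. Since $Q\to\cS$ is affine, $\pi:Q\to S$ is affine, and
$(\pi_*\cO_Q)^\Gamma=\cO_S$. By Nagata's theorem for algebraic spaces
\cite{CLO}, there is a schematically dense open embedding $i:S\to\bar S$ with
$\bar S$ proper. Let $\cI$ be the ideal of $\bar S\setminus S$.

Choose a coherent $\Gamma$-stable subsheaf $\cM\subset i_*\pi_*\cO_Q$ that
generates $\pi_*\cO_Q$ as an algebra over $S$. By Hilbert's theorem, the graded
$\cO_{\bar S}$-algebra $(\Sym\cM)^\Gamma$ is generated by finitely many of its
pieces of positive degree. Their images are coherent subsheaves of $i_*\cO_S$,
so some power $\cI^e$ multiplies all of them into $\cO_{\bar S}$. Let
$\cR\subset i_*\pi_*\cO_Q$ be the $\cO_{\bar S}$-algebra generated by
$\cI^e\cM$. Taking invariants is exact, hence
\[
\cR^\Gamma=\textstyle\sum_{j\geq0}\cI^{ej}(\cM^j)^\Gamma=\cO_{\bar S}.
\]
Set $\bar Q=\Spec_{\bar S}\cR$. The preimage of $S$ in $\bar Q$ is $Q$.

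The map $\delta$ factors as
\[
\cS\to\cS\times_S\cS=\cS\times_{\bar S}\bar\cS\to\cS\times\bar\cS.
\]
The first arrow is finite because the action is proper, and the second is a
closed embedding. This proves (1). The direct image along $\bar\cS\to\bar S$
takes the invariants of an $\cR$-module. It is exact, and it preserves coherence
by Hilbert's theorem. So (2) and (3) follow from the corresponding facts for
$\bar S$.
\end{proof}

\begin{say}[Proof of (\ref{subquot})]
We use the same letter for a representation of $\Gamma$ and for the associated
bundles on $\cS$ and $\bar\cS$. Fix an equivariant embedding $Q\subset\p(V)$.

We claim that every coherent sheaf on $\cS\times\bar\cS$ is a quotient of some
$\cE\boxtimes\cF$, where $\cF$ is coherent on $\bar\cS$ and
$\cE=V'\otimes\cO(-e)$ for a representation $V'$ and an integer $e\geq0$.
Indeed, $\cO(1)$ is relatively ample for
\[
\cS\times\bar\cS\to[\Spec k/\Gamma]\times\bar\cS.
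\]
So a high twist of the given sheaf is a quotient of the pull back of a coherent
sheaf on the target. The isotypic decomposition writes the latter as a finite
sum $\bigoplus V_i\boxtimes\cF_i$, which is a quotient of
$(\bigoplus V_i)\boxtimes(\bigoplus\cF_i)$. This proves the claim.

By (\ref{compactify}.1), $\delta_*\cO_\cS$ is coherent. Thus there is an exact
sequence
\[
\cE_{d+1}\boxtimes\cF_{d+1}\to\cdots\to\cE_0\boxtimes\cF_0
\to\delta_*\cO_\cS\to0
\]
with $\cE_p=V_p\otimes\cO(-e_p)$. Each $\cE_p$ is a subbundle of the
representation
\[
A_0:=\textstyle\bigoplus_p V_p\otimes\Sym^{e_p}V.
\]

Now let $F$ be any representation. Let $P$ be the complex with terms
$\cE_p\boxtimes(\cF_p\otimes F)$ in degree $-p$, for $0\leq p\leq d+1$. Its
cohomology is $\delta_*F$ in degree $0$, and it vanishes in all other degrees
except $-d-1$. Let $p_1:\cS\times\bar\cS\to\cS$ be the projection. By
(\ref{compactify}.3), the sheaf in degree $-d-1$ contributes to $Rp_{1*}P$ only
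in negative degrees. Since $\delta$ is finite and $p_1\delta$ is the identity,
\[
R^0p_{1*}P=F\quad\text{and}\quad R^ip_{1*}P=0\ \text{ for } i>0.
\]

Choose a smooth surjection from an affine scheme to $\bar\cS$. Its fiber powers
are affine, as $\bar\cS$ has affine diagonal. Let $\check C^\bullet$ denote the
resulting \v Cech complexes. Then $Rp_{1*}P$ is the total complex of a double
complex with the finitely many columns
\[
\cE_p\otimes_k\check C^\bullet(\cF_p\otimes F).
\]
A complex of vector spaces is the sum of its cohomology and of a contractible
complex. Cancelling the contractible summands, one column at a time, does not
change the homotopy type of the total complex (cf.\ \cite[Lem.~3.5]{EFS}). Hence
$Rp_{1*}P$ is represented by a complex with terms
\[
C^i=\textstyle\bigoplus_p\cE_p\otimes_kH^{p+i}(\bar\cS,\cF_p\otimes F).
\]
By (\ref{compactify}.2) and (\ref{compactify}.3), this is a bounded complex of
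vector bundles of constant finite rank. It is exact in positive degrees, so by
descending induction $\cK:=\ker(C^0\to C^1)$ is a subbundle of $C^0$ of constant
rank. It maps onto $H^0(C^\bullet)=F$, and $C^0$ is a subbundle of a sum of
copies of $A_0$.\qed
\end{say}

\section{Rigidifying using quadrics}

We shall take $B=A\oplus Z$, where $A$ is a representation of our group and $Z$
is a large space of auxiliary variables. A general system of quadrics in $Z$
will let us recover this decomposition. Auxiliary blocks of high rank are used
in a similar way in \cite{FGS} to compare classification problems for tensors.
We need a version that holds scheme theoretically and keeps the stabilizers.

\begin{lem}\label{general}
Fix $s\geq1$ and let $N=\dim Z$ be large enough. A general subspace
$\Lambda_0\subset\Sym^2Z$ of dimension $(s+2)N$ has the following properties.
\begin{enumerate}
\item Every nonzero element of $\Lambda_0$ has rank $>3N/4$.
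\item $\Lambda_0$ maps onto $\Sym^2Z''$ for every quotient $Z''$ of $Z$ of
dimension $\leq s+2$.
\item For $0\neq\zeta\in Z^*$, the derivative $\partial_\zeta:\Lambda_0\to Z$ is
surjective.
\item The stabilizer of $\Lambda_0$ in $\PGL(Z)$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
Set $c_0=(s+2)N$. The cone of tensors of rank $\leq3N/4$ has codimension at
least $N^2/32\geq c_0$, which gives (1). The cone of tensors of rank $\leq s+2$
in $\Sym^2Z^*$ has dimension at most $c_0$, so it meets the annihilator of
$\Lambda_0$ only in $0$. This is (2). It also gives (3), since if $\zeta'$
vanishes on $\partial_\zeta\Lambda_0$ then $\zeta\zeta'$ annihilates
$\Lambda_0$.

By (1) and (2), $\Lambda_0$ lies in the set $\Omega_0$ formed for the space $Z$.
Its stabilizer is thus finite by (\ref{proper}), so it consists of
diagonalizable elements. To get (4), it is enough to show that the fixed locus
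of any nonscalar diagonalizable $g\in\GL(Z)$ has codimension $>N^2$ in the
Grassmannian.

Take an eigenbasis $z_i$ of $Z$ such that $z_1,z_2$ have different eigenvalues.
Then so do $z_1z_i$ and $z_2z_i$ for every $i$. Hence every eigenspace of $g$ in
$\Sym^2Z$ has codimension $\geq N-1$. Let $\Lambda$ be a fixed point, and let
$a_i$ and $d_i$ be the multiplicities of the $i$th eigenvalue on $\Lambda$ and on
$\Sym^2Z/\Lambda$. We may assume that $d_1$ is the largest of the $d_i$. Set
$d=\sum d_i$; for large $N$ we have $d\geq2c_0$. The codimension of the fixed
locus at $\Lambda$ is
\[
\textstyle\sum_i a_i(d-d_i)\geq\max\{c_0(d-d_1),\ (c_0-a_1)d_1\}.
\]
We know that $(d-d_1)+(c_0-a_1)\geq N-1$. So either $d-d_1\geq(N-1)/2$, or else
$c_0-a_1\geq(N-1)/2$ and $d_1\geq c_0$. In both cases the codimension is at least
$c_0(N-1)/2>N^2$.
\end{proof}

\begin{say}[Adding auxiliary variables]\label{setup}
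Fix a vector space $A$ and an integer $s\geq1$. Let $N$ be large compared with
$s$ and $\dim A$, choose $\Lambda_0$ as in (\ref{general}), and fix a nonzero
$z_0\in Z$. Set $B=A\oplus Z$ and $c=s+(s+2)N$. Then
\[
\Sym^2B=\Sym^2A\oplus(A\otimes Z)\oplus\Sym^2Z.
\]
Since $N$ is large, we have $b/2\leq3N/4$, $m>b$ and $m>\dim\Sym^2A$. We view
$\GL(A)$ as a subgroup of $\PGL(B)$ by letting it act trivially on $Z$.

Let $Y$ be the Grassmannian of those $s$-dimensional subspaces
$\Lambda_1\subset\Sym^2A\oplus(A\otimes Z)$ that contain $Az_0$. The map
$\Lambda_1\mapsto\Lambda_1\oplus\Lambda_0$ is a $\GL(A)$-equivariant closed
embedding $Y\subset\Gr(c,\Sym^2B)$.
\end{say}

\begin{lem}\label{recover}
The induced map $[Y/\GL(A)]\to[\Gr(c,\Sym^2B)/\PGL(B)]$ is an embedding.
\end{lem}

\begin{proof}
We construct an invariant subscheme $J\subset\Gr(c,\Sym^2B)$ containing $Y$,
with an equivariant morphism $J\to\PGL(B)/\GL(A)$ that sends $Y$ to the base
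point. This suffices: if $J_0\supset Y$ is the fiber over the base point, then
$[J/\PGL(B)]=[J_0/\GL(A)]$. Since $Y$ is reduced, the assertions about $Y$ can
be checked on points.

Let $I\subset\Gr(c,\Sym^2B)\times\Gr(N,B)$ be the determinantal scheme of pairs
$(\Lambda,Z')$ for which
\[
\Lambda\to\Sym^2B/\Sym^2Z'
\]
has rank $\leq s$. We claim that its fiber over
$\Lambda=\Lambda_1\oplus\Lambda_0$ is the reduced point $Z'=Z$.

If $Z'\neq Z$, take $\zeta\in B^*$ that vanishes on $Z'$ but not on $Z$. Then
$\partial_\zeta$ kills $\Sym^2Z'$, so by (\ref{general}.3) the rank is at least
$N>s$. For $Z'=Z$ the kernel is $\Lambda_0$ and the image is $\Lambda_1$, so the
rank is $s$. A tangent vector $\theta\in\Hom(Z,A)$ to $\Gr(N,B)$ at $Z$ is
tangent to the fiber only if the induced derivation $\Sym^2Z\to A\otimes Z$ maps
$\Lambda_0$ into $\Lambda_1$. If $\theta\neq0$, compose this derivation with an
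$\alpha\in A^*$ such that $\alpha\theta\neq0$. The result is
$\partial_{\alpha\theta}$. So the image of $\Lambda_0$ has dimension at least
$N>s$, and the claim is proved.

The projection $I\to\Gr(c,\Sym^2B)$ is proper. It is therefore a closed
embedding over the invariant open set where its fibers have length $\leq1$. Over
this set, keep only the part of $I$ where the rank equals $s$. We obtain an
invariant subscheme of $\Gr(c,\Sym^2B)$, containing $Y$, on which $Z'$ and
$\Lambda'_0:=\Lambda\cap\Sym^2Z'$ are subbundles.

Next pass to the subscheme where $(Z',\Lambda'_0)$ lies in the orbit of
$(Z,\Lambda_0)$. By (\ref{general}.4), the stabilizer of $(Z,\Lambda_0)$ acts
trivially on $\p(Z)$. So $z_0$ determines an equivariant line subbundle
$\ell\subset Z'$. Finally, let $J$ be the subscheme where the multiplication map
\[
B\otimes\ell\to\Sym^2B/\Lambda
\]
has rank exactly $N$, with kernel $A'\otimes\ell$ such that $B=A'\oplus Z'$.

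At a point of $Y$ we have $Az_0\subset\Lambda$, while $Zz_0\cap\Lambda=0$ by
(\ref{general}.1). Thus $Y\subset J$ and $A'=A$ along $Y$. The triple
$(A',Z',\Lambda'_0)$ maps $J$ equivariantly to the orbit of $(A,Z,\Lambda_0)$.
By (\ref{general}.4) this orbit is $\PGL(B)/\GL(A)$.
\end{proof}

\begin{lem}\label{inomega}
Let $\Lambda_1\in Y$. Assume that $\Lambda_1\to A\otimes Z$ is injective and
$\Lambda_1\to\Sym^2A$ is surjective. Then $\Lambda=\Lambda_1\oplus\Lambda_0$
lies in $\Omega_s$.
\end{lem}

\begin{proof}
Let $B'\subset B$ have dimension $j\leq b/2$. The $\Sym^2Z$-component of an
element of $\Lambda\cap\Sym^2B'$ lies in $\Lambda_0$ and has rank $\leq j$. So it
is zero by (\ref{general}.1). Thus $\Lambda\cap\Sym^2B'$ is contained in
$\Lambda_1$ and has dimension $\leq s$.

Set $A'=B'\cap A$ and let $Z'$ be the image of $B'$ in $Z$. The kernel of
$\Sym^2B'\to\Sym^2Z$ is $A'\cdot B'$, and its image in $A\otimes Z$ is
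$A'\otimes Z'$. Hence $\Lambda\cap\Sym^2B'$ injects into $A'\otimes Z'$. Since
$\dim A'+\dim Z'=j$, its dimension is $\leq j^2/4$. This proves (\ref{omega}.1).

Let $B''$ be a quotient of dimension $j\geq1$. Let $Z''\subset B''$ be the image
of $Z$, of dimension $l$, and set $A''=B''/Z''$. If $l\geq s+2$, then by
(\ref{general}.2) the image of $\Lambda_0$ alone has dimension $>s$. Otherwise
$\Lambda_0$ maps onto $\Sym^2Z''$, which lies in the kernel of
$\Sym^2B''\to\Sym^2A''$, and $\Lambda_1$ maps onto $\Sym^2A''$. So the image of
$\Lambda$ has dimension at least
\[
\binom{l+1}2+\binom{j-l+1}2>\frac{l^2+(j-l)^2}2\geq\frac{j^2}4.
\]
This proves (\ref{omega}.2).
\end{proof}

\section{Embedding quotient stacks}

We now prove (\ref{main}). Choose an inclusion $G\subset\Gamma=\GL(E)$ and set
$Q=\Gamma\times^GW$. An ample equivariant line bundle on $W$ gives a
$\Gamma$-equivariant line bundle on $Q$ which is ample over $\Gamma/G$. The
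action on $\Gamma/G$ is linearized by Chevalley's theorem. Hence $Q$ is a
quasi-projective scheme with an equivariant embedding $Q\subset\p(V)$. It
contains $W$ as a closed subscheme, and $[Q/\Gamma]=[W/G]$. So it is enough to
treat $(Q,\Gamma)$.

\begin{say}[Choosing $A$]\label{chooseA}
Take $e_0\geq2$ and set
\[
A_1=\textstyle\bigoplus_{i+j\leq e_0}E^{\otimes i}\otimes(E^*)^{\otimes j},
\qquad A=A_1\otimes k^e\quad\text{with } e>\dim A_1.
\]
For large $e_0$ and $e$, the representation $A$ contains any given one. We
choose them so that $A$ contains $V$, and in the proper case also the $A_0$ of
(\ref{subquot}). In particular $Q\subset\p(A)$.

Write $A=\bigoplus A_\alpha$, where the $A_\alpha$ are the copies of the spaces
$E^{\otimes i}\otimes(E^*)^{\otimes j}$. Let $D\subset\Sym^2A$ be the sum of the
products $A_\alpha\cdot A_\beta$ with $\alpha\neq\beta$. It contains no nonzero
square. Choose bases
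\[
\phi_1=\mathrm{id},\phi_2,\ldots\ \text{ of }\End_\Gamma(A)
\qquad\text{and}\qquad
\mu_1,\mu_2,\ldots\ \text{ of }\Hom_\Gamma(\Sym^2A,A).
\]
\end{say}

As in the work of Gordeev and Popov \cite{GP}, the group is recovered from the
multiplication of a truncated tensor algebra.

\begin{lem}\label{stab}
Suppose that $g\in\GL(A)$ commutes with all $\phi_i$, and that
$\mu_i(gv)=g\mu_i(v)$ for all $i$ and all $v\in D$. Then $g\in\Gamma$.
\end{lem}

\begin{proof}
By the first condition, $g$ preserves every $A_\alpha$ and acts by the same map
$g_{ij}$ on all copies of $E^{\otimes i}\otimes(E^*)^{\otimes j}$. Apply the
second condition to the tensor multiplications
$A_\alpha\otimes A_\beta\to A_\gamma$; since $e\geq2$, we can always take
$\alpha\neq\beta$. This gives $g_{00}=1$ and
$g_{ij}=g_{10}^{\otimes i}\otimes g_{01}^{\otimes j}$. The pairing
$E\otimes E^*\to k$ shows that $g_{01}$ is the contragredient of $g_{10}$.
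\end{proof}

\begin{say}[The family of linear systems]\label{family}
We choose an equivariant vector bundle $\cK$ on $Q$ with equivariant maps
\[
\rho:\cK\to\Sym^2A\otimes\cO_Q\quad\text{and}\quad
\iota_1,\dots,\iota_n:\cK\to A\otimes\cO_Q
\]
in one of two ways.

\smallskip
(\ref{family}.1) For an arbitrary action, take $\cK=D\otimes\cO_Q$, let $\rho$
be the inclusion and set $n=0$.

\smallskip
(\ref{family}.2) For a proper action, apply (\ref{subquot}) to $F=\Sym^2A$. Then
$\rho$ is surjective and $(\iota_1,\dots,\iota_n)$ is injective on every fiber.

\smallskip
Set $s=2\dim A+1+\operatorname{rank}\cK$ and choose $Z$, $\Lambda_0$, $z_0$ as in
(\ref{setup}). Since $N$ is large, we can extend $z_0$ to a linearly independent
set $z_0,z_1,x_i,y_i,u_i$ in $Z$, with one $x_i$ for each $\phi_i$, one $y_i$ for
each $\mu_i$ and one $u_i$ for each $\iota_i$. Viewing $q\in Q$ as a line in
$A$, set
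\begin{multline*}
\Lambda_1(q):=Az_0\ \oplus\ qz_1\ \oplus\
\bigl\{\textstyle\sum_i\phi_i(a)x_i:a\in A\bigr\}\\
\oplus\ \bigl\{\rho(v)+\textstyle\sum_i\mu_i(\rho(v))y_i
+\sum_i\iota_i(v)u_i:v\in\cK_q\bigr\}.
\end{multline*}
This formula defines an equivariant subbundle of rank $s$, hence a
$\Gamma$-equivariant morphism $Q\to Y$.
\end{say}

\begin{lem}\label{first}
The induced map $[Q/\Gamma]\to[Y/\GL(A)]$ is an embedding.
\end{lem}

\begin{proof}
Project $\Lambda_1(q)$ to the three $\GL(A)$-stable summands
\[
Az_1,\qquad\textstyle\bigoplus_iAx_i,\qquad\Sym^2A\oplus\bigoplus_iAy_i.
\]
The images are subbundles over $Q$. The first is the line $q$. The second is the
graph of the $\phi_i$. The third is the graph of the $\mu_i$ over the image of
$\rho$, which is $D$ or $\Sym^2A$. The last two do not depend on $q$, and their
common stabilizer is $\Gamma$ by (\ref{stab}).

Let $Y'\subset Y$ be the locally closed determinantal subscheme where the three
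projections have these ranks. Then $\GL(A)\times^\Gamma Q\to Y$ factors through
$Y'$, and the three images map $Y'$ to a product of Grassmannians. The composite
is the embedding
\[
\GL(A)\times^\Gamma Q\subset\GL(A)\times^\Gamma\p(A)
\cong\p(A)\times\GL(A)/\Gamma,
\]
followed by the inclusion of $\GL(A)/\Gamma$ as an orbit. Since the composite is
an embedding, so is $\GL(A)\times^\Gamma Q\to Y'$.
\end{proof}

\begin{say}[Proof of (\ref{main})]\label{end}
Set $\Lambda(q)=\Lambda_1(q)\oplus\Lambda_0$. By (\ref{first}) and
(\ref{recover}), this embeds $[Q/\Gamma]$ into $[\Gr(c,\Sym^2B)/\PGL(B)]$.

In case (\ref{family}.1), suppose that $(a+z)^2\in\Lambda(q)$ with $a\in A$ and
$z\in Z$. Then $z^2\in\Lambda_0$ and $a^2\in D$, so $a=z=0$. Thus
$\Lambda(q)\in\Gr^\circ$, which proves (\ref{main}.1).

In case (\ref{family}.2), $\Lambda_1(q)$ injects into $A\otimes Z$ and maps onto
$\Sym^2A$. So $\Lambda(q)\in\Omega_s$ by (\ref{inomega}). The subscheme
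$\PGL(B)\times^\Gamma Q$ of $\Omega_s$ is closed in an invariant open set
$\Omega\subset\Omega_s$. By (\ref{open}) and (\ref{proper}), $[\Omega/\PGL(B)]$
is a smooth, separated, open substack of $\Fano$. In characteristic $0$, a
closed embedding of separated Deligne--Mumford stacks induces a closed embedding
of their coarse spaces. This proves (\ref{main}.2).\qed
\end{say}

\section{Equivariant maps to Hilbert schemes}

Assume that the action is proper, and keep the notation of (\ref{family}.2) and
(\ref{end}). The manifolds $X_q:=X_{\Lambda(q)}$ form an equivariant family of
subvarieties of $\p(B)\times\p(\Sym^2B^*)$. To prove (\ref{conj}) we have to put
them into a fixed projective space in such a way that none lies in a hyperplane;
otherwise the stabilizers would be infinite. The space of sections of $\cO(l,1)$
on the product is
\[
H_l:=\Sym^lB^*\otimes\Sym^2B.
\]

\begin{lem}\label{system}
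For large $l$ there are a representation $M$ of $\Gamma$ and an equivariant map
$M\to H_l$ such that, for every $q\in Q$, the map $M\to H^0(X_q,\cO(l,1))$ is
injective and its image is very ample. Moreover, $\Gamma$ acts faithfully on
$\p(M^*)$.
\end{lem}

\begin{proof}
Set $H'_l=\Sym^lB^*\otimes\Sym^2A$. We first check that $H'_l$ restricts
injectively to each $X_q$. Since $\Lambda(q)\cap\Sym^2A=0$ and $m>\dim\Sym^2A$,
the space $\Sym^2A$ is a proper subspace of $L^*=\Sym^2B/\Lambda(q)$. A nonzero
multiple of the equation of $X_q$ has the form $\sum hf_i\otimes f_i^*$, where
$f_i$ and $f_i^*$ are dual bases of $L$ and $L^*$. The $hf_i$ are linearly
independent, so it does not lie in $H'_l$.

Let $M_0$ be the sum of the irreducible representations that occur in $H_l$,
each taken once. Since $A$ contains the trivial representation, every
irreducible summand of $\Sym^2B$ occurs in $\Sym^2A$. So every summand of $M_0$
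occurs in $H'_l$. We claim that it occurs at least $l/e$ times. By the Cauchy
formula,
\[
\Sym^lB^*\cong\textstyle\bigoplus_\lambda
S_\lambda(A_1^*)\otimes S_\lambda(k^e)\otimes\Sym^{l-|\lambda|}Z^*,
\]
where $\lambda$ runs through the partitions of size $\leq l$ with at most
$\dim A_1<e$ rows. The group $\Gamma$ acts trivially on the last two factors.
Their tensor product has dimension at least
$(\lambda_1+1)(l-|\lambda|+1)\geq l/e$, and the claim follows.

Fix $\nu>\dim Q+2\dim X_q$, take $l\geq2\nu^2e$ and set $M=M_0^{\oplus2\nu}$. We
show that a general element of $\Hom_\Gamma(M,H_l)$ has the required properties.

For given $q$, the maps that are not injective on $X_q$ form a closed cone. By
the claim, $H'_l$ contains $M^{\oplus\nu}$. This gives a $\nu$-dimensional
subspace of $\Hom_\Gamma(M,H_l)$ that meets the cone only in $0$. So the cone has
codimension $\geq\nu$.

Next let $\xi\subset X_q$ be a subscheme of length $2$. The map
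$H_l\to H^0(\xi,\cO(l,1))$ is surjective, and so is its restriction to a suitable
sum of at most two irreducible summands. Hence the equivariant maps
$M_0^{\oplus2}\to H_l$ that are not surjective on $\xi$ form a proper closed
subset. The maps $M\to H_l$ that are not surjective on $\xi$ lie in the $\nu$th
power of this subset, which has codimension $\geq\nu$.

The points $q$ and the pairs $(q,\xi)$ vary in families of dimension $<\nu$, so
a general map avoids all these subsets. Finally, $M$ contains both $k$ and $E$,
so the action on $\p(M^*)$ is faithful.
\end{proof}

\begin{say}[Proof of (\ref{conj})]
Set $\p=\p(M^*)$. Let $U\subset\Hilb(\p)$ parametrize the smooth subvarieties
$X$, not contained in a hyperplane, such that
$(X,\cO(1))\cong(X_\Lambda,\cO(l,1))$ for some $\Lambda\in\Omega$. It is open by
(\ref{open}). The bundles $\cO(l,1)$ have no higher cohomology on $X_\Lambda$, so
their sections form a vector bundle over $\Omega$. After pulling back to
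$\Omega$, the morphism
\[
[U/\Aut(\p)]\to[\Omega/\PGL(B)]
\]
becomes the open set of very ample subspaces in a Grassmann bundle of this
vector bundle. So it is representable, smooth and separated. It follows that $U$
is smooth and that $\Aut(\p)$ acts on it properly.

By (\ref{system}) we have $\Gamma\subset\Aut(\p)$ and an equivariant morphism
$Q\to U$. The induced map $[Q/\Gamma]\to[U/\Aut(\p)]$ lifts the closed embedding
of (\ref{end}) along a representable, separated morphism. So it is a closed
embedding, and so is the map of coarse spaces. Equivalently,
$\Aut(\p)\times^GW$ is a closed subscheme of $U$, and it contains $W$ as a
closed subscheme.\qed
\end{say}

\section{Weak examples}

\begin{say}[Proof of (\ref{weak})]
Choose an \'etale surjection $h:T\to S$ with $T$ affine. Its fibers have at most
$d$ points, for some $d$. Choose a finite dimensional subspace
$\Pi\subset\cO(T)$ such that the evaluations at any set of at most $d+1$ points
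are linearly independent in $\Pi^*$. For $x\in S(k)$, let $M_x\subset\Pi^*$ be
the span of the evaluations at the points of $h^{-1}(x)$. Then $M_x$ determines
$x$.

We construct morphisms $v_1,\dots,v_r:T\to\Pi^*$ whose values at each $t$ span
$M_{h(t)}$. Let $R=T\times_ST$, with projections $p_1,p_2$. Then $p_2$ maps
$p_1^{-1}(t)$ bijectively onto $h^{-1}(h(t))$. Cover $R$ by finitely many open
sets that are standard \'etale over $T$ via $p_1$. Each has the form
\[
R'=(g\neq0)\subset\bar R=\Spec\cO(T)[u]/(P),\qquad P\text{ monic}.
\]
For large $n$ there is a linear map $f\mapsto\tilde f$ from $\Pi$ to
$g\cO(\bar R)$ such that $\tilde f=g^np_2^*f$ on $R'$. For $0\leq j<\deg P$, the
rule $f\mapsto\Tr_{\bar R/T}(u^j\tilde f)$ defines a morphism $T\to\Pi^*$. Since
$\tilde f$ vanishes outside $R'$, its value at $t$ is
\[
f\mapsto\textstyle\sum_{y\in R'_t}u(y)^jg(y)^nf(p_2(y)).
\]
The function $u$ separates the points of $R'_t$. By Vandermonde's determinant,
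these values span the evaluations at the points of $p_2(R'_t)$. Letting $R'$
vary, we get the $v_i$.

Together they give a morphism $v:T\to\Hom(k^r,\Pi^*)$. Two linear maps
$k^r\to\Pi^*$ are in the same $\GL_r$-orbit exactly when they have the same
image. So $v(t)$ and $v(t')$ are in the same orbit exactly when $h(t)=h(t')$.
Apply (\ref{main}.1) to the action of $\GL_r$ on $\Hom(k^r,\Pi^*)$ and pull back
the resulting family by $v$.\qed
\end{say}

In these families the dimension of $\Aut(X_t)$ jumps in general, so they do not
lie in a separated moduli problem. This is why (\ref{weak}) needs no hypothesis
while (\ref{res}) does.

\section{Open problems}

Our manifolds are smooth because they are projective bundles, however special
the linear system $\Lambda$ may be. We have no substitute for this when the
Picard number is $1$.

\begin{ques}
Do (\ref{res}) and (\ref{aut}) hold for Fano manifolds of Picard number $1$?
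\end{ques}

The subspaces of separated fine moduli spaces of Fano manifolds are described by
(\ref{res}), but our embeddings have large codimension.

\begin{ques}
Which smooth, separated algebraic spaces are open in $\Fano$? Does every smooth
toric variety occur?
\end{ques}

Fano manifolds of a given dimension form a bounded family, so the dimension of
our examples has to grow with $W$. Outside the Fano class this argument does not
apply.

\begin{ques}
Is there an $n$ such that every smooth toric variety embeds into a separated
moduli space of smooth polarized varieties of dimension $n$?
\end{ques}

\end{document}
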